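\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A\arabic{alemma}}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bA}{\overline{A}}
\newcommand{\bB}{\overline{B}}
\newcommand{\bE}{\overline{E}}
\newcommand{\bG}{\overline{G}}
\newcommand{\bL}{\overline{L}}
\newcommand{\bM}{\overline{M}}
\newcommand{\bP}{\overline{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
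\DeclareMathOperator{\Spec}{Spec}
\newcommand{\avol}{\widehat{\vol}}

\title[Points of bounded height and large degree]{Counting algebraic points of bounded height and large degree on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a projective variety over a number field, and let $h$ be the height given by an ample line bundle with a continuous adelic metric. We prove that the number of points of $V$ with height at most $t$ and degree at most $e$ is $\exp((S(t)+o(1))e^2)$ as $e$ tends to infinity. Here $S$ is an explicit monotone function, built from the arithmetic volumes of the curves in $V$, and $t$ is any point at which $S$ is continuous.

We also show that $S(t)$ is positive beyond the level at which there are infinitely many points. Almost all points then lie on finitely many curves, and we find the order of growth of the logarithm of the number of points that avoid all curves of small degree. Finally, we prove that the Galois orbits of almost all points on a curve are equidistributed.
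\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $V$ be a projective variety over a number field, and let $h$ be an absolute logarithmic height attached to an ample line bundle on $V$. By Northcott's theorem, the number $N(V,e,t)$ of points of degree at most $e$ and height at most $t$ is finite. For the rational points of $\IP^n$ over a number field, Schanuel \cite{Sch79} found the asymptotics as $t$ grows. Points of higher degree were counted in \cite{Schm93, MV07, Wid09, Gui17}, among others. Frei and Widmer \cite{FW} extended Schanuel's theorem to heights such as $h(\theta\alpha)$, with $\theta$ a fixed algebraic number, and they proposed to count with these heights over all fields of a given degree.

These asymptotic results concern projective space, and they keep the degree fixed. In this article we fix the height and let the degree grow. Less is known in this direction. For the Weil height on $\IP^1$ and $t>0$, Dubickas \cite{Dub18} proved that
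\[
\log N(\IP^1,e,t)\sim te^2 .
\]
Orloski and Sardari \cite{OS23} counted algebraic integers of large degree whose conjugates follow a given measure, and obtained half its logarithmic energy as the coefficient of $e^2$. In higher dimension, the estimates of Schmidt \cite{Schm93} and Moriwaki \cite{Mor04} give $\log N(V,e,t)\ll e^2$, but they do not determine the constant.

Theorem \ref{main} determines the constant for every variety and every continuous adelic metric. It includes the range of small heights, where the answer is no longer a linear function of $t$. Theorem \ref{threshold} says when the constant is positive, and Theorems \ref{halphen} and \ref{equi} describe where the points lie.

We need some notation. By a variety we mean an integral projective scheme over $\Q$, which need not be geometrically irreducible. So varieties over number fields are included, and all degrees are taken over $\Q$. A curve is a variety of dimension one, and a point is a closed point. Let $V$ have positive dimension and let $L$ be an ample line bundle on $V$. For each place of $\Q$ we choose a continuous metric on the analytification of $L$, and we require that all but finitely many of these metrics come from one integral model. We call the result an adelic line bundle $\bL$, and we write $h=h_{\bL}$ for its absolute logarithmic height. No positivity is imposed on the metrics. For a non-empty open set $U\subseteq V$ put
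\[
N(U,e,t):=\#\{P\in U:\ \deg P\leq e,\ h(P)\leq t\}.
\]
Counting geometric points instead changes this by a factor of at most $e$.

Let $C\subseteq V$ be a curve with normalization $\widetilde C$. With $\|\cdot\|_v$ denoting the supremum norm at the place $v$, the arithmetic volume function of $C$ is
\[
\vol_C(s):=\lim_{m\to\infty}\frac{2}{m^2}\log\#\left\{\sigma\in H^0(\widetilde C,mL):
\begin{array}{l}\|\sigma\|_p\leq 1\text{ for all primes }p,\\ \|\sigma\|_\infty\leq \exp(-ms)\end{array}\right\}.
\]
It is positive exactly on a half-line $s<\mu_C$, and $\mu_C$ is the essential minimum of $h$ on $C$ (see \cite{Bal21,QY22}, or Theorem \ref{curves} below). We define
\begin{equation}\label{defS}
S_C(t):=\inf_{s<\mu_C}\frac{(t-s)^2}{2\vol_C(s)},\qquad S_U(t):=\sup_{C\cap U\neq\emptyset}S_C(t),
\end{equation}
where the supremum runs over all curves in $V$ that meet $U$.

\begin{theorem}\label{main}
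The function $S_U$ is finite and non-decreasing. If it is continuous at $t$, then, as $e$ tends to infinity,
\[
\log^+N(U,e,t)=(S_U(t)+o(1))\,e^2 .
\]
If moreover $S_U(t)>0$, then the supremum in \eqref{defS} is attained, and only by finitely many curves. For some $c>0$ and all large $e$, these curves contain all but a proportion $\exp(-ce^2)$ of the points counted.
\end{theorem}

Thus at most countably many $t$ are excluded. For these we show that the limit points of $e^{-2}\log^+N(U,e,t)$ lie between $S_U(t-0)$ and $S_U(t)$. We do not obtain a rate of convergence. By the uniform bound of Loher and Masser \cite{LM04}, a single number field accounts for at most $\exp(O(e))$ of our points. Hence the asymptotic formula also holds for the number of isomorphism classes of the fields $\Q(P)$.

The theorem is most informative when $S_U(t)>0$. Let $\nu(U)$ be the infimum of those $t$ for which $U$ has infinitely many points of height at most $t$. For $t<\nu(U)$ the function $N(U,e,t)$ is bounded. It turns out that there is no range of intermediate growth.

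\begin{theorem}\label{threshold}
If $t>\nu(U)$, then $S_U(t)>0$, and $N(U,e,t)\geq\exp(ce^2)$ for some $c>0$ and all large $e$.
\end{theorem}

In particular, the essential minimum $\sup_U\nu(U)$ of $V$ is the level above which every open set contains $\exp(ce^2)$ points.

Let us look at three examples; the computations are in the appendix. For the Weil height on $\IP^n$ we get $\log N(\IP^n,e,t)\sim te^2$ for all $t>0$, independently of $n$. The last part of Theorem \ref{main} gives the finer relation
\begin{equation}\label{exPn}
N(\IP^n,e,t)\sim\frac{5^{n+1}-2\cdot3^{n+1}+1}{8}\,N(\IP^1,e,t).
\end{equation}
For instance, however large $t$ is, almost all points of $\IP^2$ with height at most $t$ lie on the nine lines $x_i=0$ and $x_i=\pm x_j$.

Next consider the height of \cite{FW}. Let $\theta$ be a quadratic irrational with conjugate $\theta'$, and let $h$ be the Weil height. For every $t>0$ we find
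\begin{equation}\label{extheta}
\log\#\{\alpha\in\overline\Q:\ \deg\alpha\leq e,\ h(\theta\alpha)\leq t\}
\sim\max\left\{\frac t2,\ t-\frac{h(\theta/\theta')}{4}\right\}e^2 .
\end{equation}
So the twist never increases the leading constant, in analogy with \cite[Theorem 2]{FW}.

Finally, take the height on $\IP^1$ with the Euclidean norm at infinity. Its essential minimum is $\mu=\frac12\log2$, and
\begin{equation}\label{exFS}
S_{\IP^1}(t)=t-\tfrac14\quad\text{for }t\geq\tfrac12,\qquad
S_{\IP^1}(t)\sim\sqrt{(t-\mu)/3}\quad\text{as }t\downarrow\mu .
\end{equation}

The next theorem explains why only curves appear in \eqref{defS}. It is uniform in both $e$ and $D$.

\begin{theorem}\label{halphen}
Let $n\geq2$ and $t>0$. For positive integers $e$ and $D$, let $N_D(e,t)$ be the number of points of $\IP^n$ with degree at most $e$ and Weil height at most $t$ that lie on no curve of degree less than $D$. There are $c_1,c_2,c_3>0$, depending only on $n$ and $t$, such that
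\[
N_D(e,t)\leq\exp(c_1e^2/D),
\]
and such that $N_D(e,t)\geq\exp(c_2e^2/D)$ whenever $D\leq c_3e^{1-1/n}$.
\end{theorem}

It remains to describe the points on a curve. The usual equidistribution theorems need points whose height tends to the essential minimum. For typical points this restriction can be dropped.

\begin{theorem}\label{equi}
Let $V=C$ be a smooth curve, let $t>\mu_C$, and let $v$ be a place of $\Q$. There is a probability measure $\rho_v$ on $C_v^{\mathrm{an}}$ with the following property. For every continuous $\varphi$ and every $\eta>0$ there is $c>0$ such that, for large $e$, the inequality
\[
\Bigl|\frac1{\deg P}\sum_{z\in P(\overline\Q_v)}\varphi(z)-\int\varphi\,d\rho_v\Bigr|<\eta
\]
holds for all but a proportion $\exp(-ce^2)$ of the points counted by $N(C,e,t)$.
\end{theorem}

The measure depends in general on $t$. Which measures can occur as limits of Galois orbits is studied in \cite{Smi24,OS23,QYa26}.

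Several ideas in the proofs come from earlier work. Our lower bounds rest on the arithmetic Bertini theorem of Charles \cite{Cha21} and its refinement by Wilms \cite{Wil22}. For the upper bound on a curve we filter sections by their order of vanishing, as one does for Okounkov bodies \cite{Yua09}. The two bounds match because of an orthogonality estimate of the type found in \cite{BDPP}, which was carried over to Arakelov geometry in \cite{Che11,Iko15}. Formula \eqref{defS} is a polar transform of the volume, in the spirit of \cite{LX16}; a related duality for the essential minimum is the subject of \cite{BMQS}. Theorem \ref{threshold} uses the slicing argument of \cite{Bal21,QY22}, stopped one step early. The description of points by small equations in the proof of Theorem \ref{halphen} is akin to \cite{Phi00,Cou20}, and Theorem \ref{equi} uses the variational principle of \cite{SUZ}.

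The article is organized as follows. Section \ref{prelim} lists what we need from Arakelov geometry. In Section \ref{upper} we prove an upper bound for ample Hermitian line bundles on arithmetic surfaces, and in Section \ref{seccurves} we settle the case of curves. Theorem \ref{halphen} is proved in Section \ref{sechalphen}, independently of the preceding sections, and Theorem \ref{main} is deduced in Section \ref{secmain}. Sections \ref{secthreshold} and \ref{secequi} contain the proofs of Theorems \ref{threshold} and \ref{equi}.

We write line bundles additively and put $\log^+x=\log\max\{1,x\}$. The letter $e$ always stands for a degree.

\section{Preliminaries on Hermitian line bundles}\label{prelim}
A model of a variety is an integral projective flat scheme $\cX$ over $\Z$ with this variety as generic fibre. A \emph{model bundle} $\bA$ is a $\Q$-line bundle on some model, with a smooth conjugation-invariant Hermitian metric. If $\bP$ is the closure of a point $P$, then $h_{\bA}(P)=(\bA\cdot\bP)/\deg P$. For real $s$, we obtain $\bA+s$ by multiplying the Archimedean metric by $\exp(-s)$. This adds $s$ to the height.

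A section is \emph{small} if its supremum norm is at most $1$, and $\bA$ is \emph{effective} if a positive multiple has a nonzero small section. In that case $h_{\bA}\geq0$ on a dense open set. On a model with smooth generic fibre, $\bA$ is \emph{ample} if it is relatively ample, has positive curvature, and the sections of all sufficiently divisible multiples have a $\Z$-basis with norms less than $1$. The height of an ample bundle is bounded below by a positive constant. Every model bundle is a difference of two ample ones, and ampleness is preserved by restriction to a closed arithmetic subvariety with smooth generic fibre; see \cite[Section 2.1]{Cha21}.

Suppose the generic fibre is smooth of dimension $j\geq1$. For a nonzero rational section $\sigma$ of $m\bA$ we have
\begin{equation}\label{induction}
\bA^{j-1}\cdot\bB\cdot\dv\sigma=m\,\bA^{j}\cdot\bB+\int_{\cX(\IC)}\log\|\sigma\|\,c_1(\bA)^{j-1}c_1(\bB).
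\end{equation}
The next lemma combines the density theorems stated in \cite[Section 1.2]{Cha21} with \cite[Theorem 1.3]{Wil22}.

\begin{lemma}[Charles, Wilms]\label{bertini}
Let $\bA$ be an ample Hermitian line bundle on $\cX$, and let $\eps>0$. As $m\to\infty$, a proportion tending to $1$ of the small sections $\sigma$ of $m\bA$ have the following two properties: $\dv\sigma$ is a horizontal prime divisor with smooth generic fibre, and
\[
\int_{\cX(\IC)}\bigl|\log\|\sigma\|\bigr|\,c_1(\bA)^j\leq\eps m .
\]
\end{lemma}

For the rest of this section, $C$ is a smooth curve. Any finite set of model bundles on $C$ can be pulled back to a common regular model, and this does not change heights, intersection numbers or volumes. We write $\deg A$ for the degree on $C$, so that $(\bA+s)\cdot\bB=\bA\cdot\bB+s\deg B$. We call $\bA$ \emph{nef} if its curvature is semipositive and it meets every prime divisor non-negatively. Nefness is preserved by pull-back. A nef bundle meets an effective one non-negatively, and the sum of a nef and an ample bundle on the same model is ample \cite{Zha92}. The volume $\avol(\bA)$ is the limit of $2m^{-2}\log\#\{\text{small sections of }m\bA\}$. It does not decrease when an effective bundle is added.

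\begin{lemma}\label{facts}
Model bundles on $C$ have the following properties.
\begin{enumerate}[(i)]
\item If $\deg B=0$, then $\bB^2\leq0$.
\item If $\bA$ is nef, then $\avol(\bA)=\bA^2$, and this is positive if $\bA$ is ample.
\item If $\bA$ and $\bB$ are nef, then $\avol(\bA-\bB)\geq\bA^2-2\bA\cdot\bB$.
\item If $\avol(\bG)>0$ and $\eps>0$, then $\bG=\bA+\bE$ with $\bA$ nef, $\bE$ effective, and $\bA^2\geq\avol(\bG)-\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the Hodge index theorem of Faltings and Hriljac \cite{Fal84}, and (ii) is the arithmetic Hilbert--Samuel formula, see \cite{Mor16}. Part (iii) is \cite[Theorem 2.2]{Yua08} together with Minkowski's theorem, after adding a small ample bundle to both $\bA$ and $\bB$. Part (iv) is the arithmetic Fujita approximation theorem of Chen \cite{Che10} and Yuan \cite[Theorem C]{Yua09}.
\end{proof}

Now let $\bL$ be an adelic line bundle of positive degree on $C$; we refer to \cite{Mor16} for the general theory. The function $\vol_C(s)=\avol(\bL-s)$ is non-increasing and has Lipschitz constant $2\deg L$, because shrinking a symmetric convex body in dimension $r$ by a factor $\exp(-a)$ divides the number of lattice points by at most $(3\exp a)^r$. It is positive for $s$ near $-\infty$ and zero for $s$ near $+\infty$.

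We draw some consequences for $S_C$. For $t<\mu_C$ the choice $s=t$ gives $S_C(t)=0$. For $t>\mu_C$ the quotient in \eqref{defS} tends to infinity as $s\to-\infty$ and as $s\to\mu_C$, so the infimum is attained and is positive. Clearly $S_C$ is non-decreasing. As an infimum of continuous functions, it is therefore continuous from the right. On $(\mu_C,\infty)$ its square root is concave, so $S_C$ is continuous except possibly at $\mu_C$.

For every $\eta>0$ there is a model bundle $\bL'$ with generic fibre $L$ such that $\sum_v\sup|\log(\|\cdot\|_v/\|\cdot\|'_v)|\leq\eta$; this holds on any variety. Then $|h-h'|\leq\eta$. Multiplying sections by suitable integers gives $\vol'_C(s+\eta)\leq\vol_C(s)\leq\vol'_C(s-\eta)$, and hence
\begin{equation}\label{approx}
|\mu_C-\mu'_C|\leq\eta,\qquad S'_C(t-\eta)\leq S_C(t)\leq S'_C(t+\eta).
\end{equation}
For a nef model bundle $\bM$, the number $\bM\cdot\bL$ is defined as the limit of $\bM\cdot\bL'$ as $\eta\to0$, and $|\bM\cdot\bL-\bM\cdot\bL'|\leq\eta\deg M$.

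\section{An upper bound on arithmetic surfaces}\label{upper}
In this section $\bA$ is an ample model bundle on a regular model $\cX$ of a smooth curve $C$. We write $k=H^0(C,\cO_C)$ and $\omega=c_1(\bA)$. Let $\mathcal P(T)$ be the set of points $P$ of $C$ with $\bA\cdot\bP\leq T$, where $T\geq2$. Implied constants may depend on $\cX$ and $\bA$.

\begin{proposition}\label{ample}
As $T$ tends to infinity, we have
\[
\log^+\#\mathcal P(T)\leq(1+o(1))\frac{T^2}{2\bA^2}.
\]
\end{proposition}

The statement is homogeneous in $\bA$, so we assume that $\bA$ is a line bundle. Since $h_{\bA}\gg1$, all $P\in\mathcal P(T)$ satisfy $\deg P\ll T$.

\begin{lemma}\label{classes}
The divisors $\bP$ with $P\in\mathcal P(T)$ lie in $T^{O(1)}$ classes of $\Pic(\cX)$.
\end{lemma}
\begin{proof}
Regard $C$ as a curve over $k$ with Jacobian $J$, and fix a divisor $\xi$ of degree $d>0$ over $k$. Let $z$ be a geometric point of $P$. The class of $dP-(\deg_kP)\xi$ in $J(k)$ is the sum of the $\deg_kP$ conjugates of $dz-\xi$, and each of them has N\'eron--Tate height $O(h_{\bA}(P))$. By the triangle inequality, the square root of the N\'eron--Tate height of this class is $O(T)$. The Mordell--Weil theorem now leaves $T^{O(1)}$ possibilities for the class of $P$ in $\Pic(C)$.

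The intersection multiplicities of $\bP$ with the finitely many components of the singular fibres of $\cX\to\Spec\cO_k$ are integers of size $O(T)$. Suppose that two points have the same multiplicities and the same class in $\Pic(C)$. Then the difference of their closures is linearly equivalent to a vertical divisor that has degree zero on every vertical curve. By Zariski's lemma this divisor is a rational combination of fibres. Such divisors lie in finitely many classes, since only finitely many fibres are multiple and the class group of $k$ is finite.
\end{proof}

The space $C(\IC)$ is a disjoint union of compact Riemann surfaces $C_\iota$, one for each embedding $\iota$ of $k$, and they all have the same $\omega$-volume. For $z\in C_\iota$ let $g_z$ be the Green function on $C_\iota$ which behaves like $\log|w-z|$ near $z$, whose Laplacian away from $z$ is a multiple of $\omega$, and which satisfies $\int g_z\,\omega=0$. Extend it by zero to $C(\IC)$, and put $g_P=\sum_{z\in P(\IC)}g_z$.

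The map $z\mapsto g_z$ is continuous with values in $L^1(\omega)$, and the closed convex hull of a compact set in a Banach space is compact. Hence the functions $g_P/T$ with $P\in\mathcal P(T)$ lie in a compact subset of $L^1(\omega)$ that does not depend on $T$.

Fix $0<\eps<1$. By Lemma \ref{classes}, we can split $\mathcal P(T)$ into $O_\eps(T^{O(1)})$ sets $\cF$ such that for all $P,P'\in\cF$ the divisors $\bP$ and $\bP'$ are linearly equivalent and
\begin{equation}\label{close}
\int|g_P-g_{P'}|\,\omega\leq\eps T .
\end{equation}
Fix one such $\cF$, choose $P_0\in\cF$ with $\bA\cdot\bP_0$ maximal, and put $T'=(1+3\eps)T$.

\begin{lemma}\label{differences}
For large $T$ there are rational functions $f_P$ $(P\in\cF)$ with $\dv f_P=\bP-\bP_0$ such that, whenever $P\neq P'$, the effective divisor $E=\dv(f_P-f_{P'})+\bP_0$ satisfies $\bA\cdot E\leq T'$.
\end{lemma}
\begin{proof}
Take any $f_P$ with the stated divisor. The function $\log|f_P|-g_P+g_{P_0}$ is harmonic, so it equals a constant $c_\iota$ on $C_\iota$. Every nonzero rational function $f$ satisfies $\bA\cdot\dv f=\int\log|f|\,\omega$. Therefore the choice of $P_0$ gives $\sum_\iota c_\iota\leq0$. By Dirichlet's unit theorem, we can multiply $f_P$ by a unit of $\cO_k$ so that $c_\iota\leq O(1)$ for all $\iota$. Then
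\[
\log|f_P-f_{P'}|\leq|g_P-g_{P_0}|+|g_{P'}-g_{P_0}|+O(1).
\]
Integrating and using \eqref{close}, we get $\bA\cdot E\leq T+2\eps T+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ample}]
By Lemma \ref{bertini} and \eqref{induction}, there is a small section $\sigma$ of some $m\bA$ such that $Y=\dv\sigma$ is a horizontal prime divisor and
\[
y:=\bA\cdot Y\geq(1-\eps)m\bA^2 .
\]
We fix it independently of $T$. We have $Y=\Spec\mathfrak o$, where $\mathfrak o$ is an order in a number field, say of degree $r$. For an effective divisor $E'$ not containing $Y$, let $(Y,E')$ be the logarithm of the cardinality of the finite ring $\cO(Y\cap E')$. Since $\sigma$ is small,
\begin{equation}\label{finitepart}
0\leq(Y,E')=m\bA\cdot E'+\sum_{z\in E'(\IC)}\log\|\sigma(z)\|\leq m\bA\cdot E'.
\end{equation}

Put $\Lambda_j=H^0(\cX,\cO(\bP_0-jY))$ for $j\geq0$. The functions $f_P$ are distinct elements of $\Lambda_0$, and $\Lambda_j/\Lambda_{j+1}$ embeds in the invertible $\mathfrak o$-module $I_j=\cO(\bP_0-jY)|_Y$. Suppose that $f=f_P-f_{P'}$ lies in $\Lambda_j\setminus\Lambda_{j+1}$, let $\bar f$ be its image in $I_j$, and let $E$ be as in Lemma \ref{differences}. Applying \eqref{finitepart} to $E-jY$ gives
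\[
0\leq\log[I_j:\mathfrak o\bar f]=(Y,E-jY)\leq m(T'-jy)=:B_j .
\]
In particular $j\leq T'/y$. Let $q_j=\lfloor\exp(B_j/r)\rfloor+1$. Then $[I_j:q_jI_j]=q_j^r>\exp B_j$, so $\bar f\notin q_jI_j$.

Hence, for $j\leq T'/y$, the functions $f_P$ in a given coset of $\Lambda_j$ meet at most $q_j^r\leq2^r\exp B_j$ cosets of $\Lambda_{j+1}$. For $j>T'/y$, a coset of $\Lambda_j$ contains at most one of them. We conclude that
\begin{align*}
\log\#\cF&\leq\sum_{0\leq j\leq T'/y}(B_j+r\log2)=\frac{mT'^2}{2y}+O_\eps(T)\\
&\leq\frac{(1+3\eps)^2}{1-\eps}\cdot\frac{T^2}{2\bA^2}+O_\eps(T).
\end{align*}
Summing over the sets $\cF$ and letting $\eps\to0$ finishes the proof.
\end{proof}

\section{The theorem for curves}\label{seccurves}
Let $C$ be a smooth curve and $\bL$ an adelic line bundle of positive degree on $C$. Let $\cM$ be the set of nef model bundles of degree $1$. Besides the case of curves in Theorem \ref{main}, the following result gives a second formula for $S_C$.

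\begin{theorem}\label{curves}
Let $t$ be real.
\begin{enumerate}[(i)]
\item We have $\limsup_{e}e^{-2}\log^+N(C,e,t)\leq S_C(t)$. If $t<\mu_C$, then $N(C,e,t)$ is bounded.
\item If $\bM\in\cM$ and $\bM\cdot\bL<t$, then $\liminf_{e}e^{-2}\log^+N(C,e,t)\geq\bM^2/2$.
\item If $t>\mu_C$, then $S_C(t)=\sup\{\bM^2/2:\ \bM\in\cM,\ \bM\cdot\bL<t\}$.
\end{enumerate}
In particular, $e^{-2}\log^+N(C,e,t)$ tends to $S_C(t)$ for every $t\neq\mu_C$.
\end{theorem}

By \eqref{approx} and the continuity properties of $S_C$, it suffices to prove this when $\bL$ is a model bundle.

\begin{proof}[Proof of (i)]
If $t<s<\mu_C$, then $\bL-s$ is effective, so $h\geq s$ outside a finite set. Now let $t\geq\mu_C$ and $s<\mu_C$, and let $0<\eps<\vol_C(s)$. Write $\bL-s=\bA+\bE$ as in Lemma \ref{facts}(iv), and choose an ample $\bB$ on a regular model carrying $\bA$. All but finitely many points with $h(P)\leq t$ satisfy $h_{\bA}(P)\leq t-s$. They also satisfy $h_{\bB}(P)\leq c$ for some $c>0$, since $L$ is ample. For rational $\eta>0$, apply Proposition \ref{ample} to $\bA+\eta\bB$ with $T=e(t-s+\eta c)$. Letting $\eta\to0$, we obtain
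\[
\limsup_e\frac{\log^+N(C,e,t)}{e^2}\leq\frac{(t-s)^2}{2\bA^2}\leq\frac{(t-s)^2}{2(\vol_C(s)-\eps)} .
\]
Now let $\eps\to0$ and take the infimum over $s$.
\end{proof}

\begin{proof}[Proof of (ii)]
After taking a convex combination with an ample bundle of degree $1$, we may assume that $\bM$ is ample on a regular model carrying $\bL$. Let $m_0\bM$ be a line bundle, let $m$ be the largest multiple of $m_0$ with $m\leq e$, and fix a small $\eps>0$. By Lemma \ref{facts}(ii), there are $\exp((\bM^2/2+o(1))m^2)$ small sections $\sigma$ of $m\bM$ with the properties in Lemma \ref{bertini}. For each of them, $\dv\sigma=\bP$ with a point $P$ of degree $m$. The form $c_1(\bL)$ is bounded by a multiple of $c_1(\bM)$, so \eqref{induction} gives
\[
h(P)=\bM\cdot\bL+O(\eps)\leq t .
\]
Two of these sections with the same divisor differ by a unit of $\cO_k$. By the integral bound in Lemma \ref{bertini}, the logarithms of the absolute values of its conjugates are $O(m)$. There are only $m^{O(1)}$ such units, and the claim follows.
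\end{proof}

\begin{proof}[Proof of (iii)]
By (i) and (ii), the supremum is at most $S_C(t)$. For the converse, let the infimum in \eqref{defS} be attained at $s$, and put
\[
\bG=\bL-s,\qquad \gamma=\avol(\bG),\qquad w=t-s .
\]
Then $S_C(t)=w^2/(2\gamma)$. The choice of $s$ means that
\begin{equation}\label{optimal}
\avol(\bG-\tau)\leq\gamma(1-\tau/w)^2\quad\text{for all real }\tau;
\end{equation}
note that the left-hand side vanishes if $s+\tau\geq\mu_C$. For small $\eps>0$ write $\bG=\bA+\bE$ as in Lemma \ref{facts}(iv), so that $\gamma-\eps\leq\bA^2\leq\gamma$. Put $u=\deg A$. The implied constants below are independent of $\eps$ and $\bA$.

We first determine $u$. Lemma \ref{facts}(iii) for $\tau\geq0$, and Lemma \ref{facts}(ii) for $\tau<0$, give
\[
\avol(\bG-\tau)\geq\avol(\bA-\tau)\geq\gamma-\eps-2\tau u .
\]
Comparison with \eqref{optimal} yields $2\tau(\gamma/w-u)\leq\eps+\tau^2\gamma/w^2$. Taking $\tau=\pm\sqrt\eps$, we get
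\begin{equation}\label{degreeA}
u=\gamma/w+O(\sqrt\eps).
\end{equation}

Next we bound $\bA\cdot\bG$. Fix nef bundles with $\bG=\bB_1-\bB_2$, independently of $\eps$, and let $0<\tau<1/2$ be rational. The bundle $\bG-(1-\tau)\bE=(1-\tau)\bA+\tau\bG$ is the difference of the nef bundles $(1-\tau)\bA+\tau\bB_1$ and $\tau\bB_2$. So Lemma \ref{facts}(iii) shows that
\begin{align*}
\gamma&\geq\bigl((1-\tau)\bA+\tau\bG\bigr)^2-\tau^2\bB_2^2\\
&\geq(1-\tau)^2(\gamma-\eps)+2\tau(1-\tau)\bA\cdot\bG-O(\tau^2).
\end{align*}
With $\sqrt\eps\leq\tau\leq2\sqrt\eps$ this gives
\begin{equation}\label{orth}
\bA\cdot\bG\leq\gamma+O(\sqrt\eps).
\end{equation}

By \eqref{degreeA} and \eqref{orth}, the bundle $\bM=\bA/u\in\cM$ satisfies
\[
\bM\cdot\bL=s+\frac{\bA\cdot\bG}{u}\leq t+O(\sqrt\eps),\qquad
\frac{\bM^2}{2}=S_C(t)+O(\sqrt\eps).
\]
To get a strict inequality, apply this with $t'\in(\mu_C,t)$ in place of $t$, and let $t'\to t$. Since $S_C$ is continuous at $t$, the proof is complete.
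\end{proof}

\section{Proof of Theorem \ref{halphen}}\label{sechalphen}
In this section $h$ is the Weil height, and implied constants depend only on $n$ and $t$. We write $H_Y$ for the Hilbert function of a variety $Y\subseteq\IP^n$; it is non-decreasing. We use two known results. The first is \cite[Corollaire 3]{CP99}, and the second is a special case of \cite[Theorem 2.9.19]{BG06}.

\begin{lemma}[Chardin, Philippon]\label{CP}
Let $Y\subseteq\IP^n$ be a $j$-dimensional irreducible component of an intersection of hypersurfaces of degree at most $\beta$, and let $m=(n-j)(\beta-1)$. Then $H_Y(b)\geq\binom{b-m+j}{j}\deg Y$ for all $b>m$.
\end{lemma}

\begin{lemma}[Bombieri, Vaaler]\label{siegel}
Let $a=(a_1,\ldots,a_{2f})$ be a nonzero vector over a number field of degree $f$, with projective height $h(a)$. Then $\sum x_ia_i=0$ for some nonzero $x\in\Z^{2f}$ with $\max|x_i|\leq\sqrt{2f}\exp h(a)$.
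\end{lemma}

The main step is to show that every positive-dimensional variety through one of our points has a large Hilbert function.

\begin{lemma}\label{hilbert}
There is a constant $c=c(n)$ with the following property. Let $P\in\IP^n$ be a point of degree $f$ that lies on no curve of degree less than $D$, and let $b=\lfloor cf/D\rfloor$. Then $H_Y(b)\geq2f$ for every variety $Y\ni P$ of positive dimension.
\end{lemma}
\begin{proof}
Let $W_i$ be the common zero set of the forms of degree $i$ over $\Q$ that vanish at $P$. These sets decrease from $W_0=\IP^n$ to $P$. For $1\leq j\leq n$ let $\beta_j$ be the least $i$ such that $W_i$ has dimension less than $j$ at $P$, and put $\beta_{n+1}=0$. Write $\beta=\beta_1$. Since $P$ is isolated in $W_\beta$, we have the following fact.
\begin{itemize}
\item[($*$)] For every variety $Y\ni P$ of positive dimension, some form of degree $\beta$ vanishes at $P$ but not on $Y$.
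\end{itemize}

Let $j$ be the least index with $\beta_j>4n\beta_{j+1}$, so that $\beta\leq(4n)^n\beta_j$. The set $W_{\beta_j-1}$ has dimension exactly $j$ at $P$. Let $Z$ be a $j$-dimensional component through $P$. A form of degree $\beta_j-1$ vanishes on $Z$ if it vanishes at $P$, and therefore $H_Z(\beta_j-1)\leq f$. If $j<n$, then $Z$ is also a component of $W_{\beta_{j+1}}$, and Lemma \ref{CP} applies with $m<\beta_j/4$. It gives
\[
f\geq H_Z(\beta_j-1)\geq\frac{(\beta_j/2)^j}{j!}\deg Z .
\]
This is also true if $j=n$, because then $Z=\IP^n$. Starting from $Z$, we apply ($*$) $j-1$ times, each time keeping a component through $P$. By B\'ezout's theorem we arrive at a curve through $P$ of degree at most $\beta^{j-1}\deg Z\ll f/\beta$. Hence $\beta\ll f/D$.

Lemma \ref{CP} for the component $P$ of $W_\beta$ gives $H_P(n\beta)=f$. Now let $Y$ be as in the statement, and let $F$ be a form given by ($*$). Multiplication by $F$ is injective on the homogeneous coordinate ring of $Y$, and its cokernel maps onto that of $P$. Thus
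\[
H_Y((n+1)\beta)\geq H_Y(n\beta)+H_P((n+1)\beta)\geq2f .
\]
All constants in this proof depend only on $n$, and the lemma follows.
\end{proof}

We can now prove the upper bound. Fix $f\leq e$ such that some point of degree $f$ is counted by $N_D(e,t)$, and let $b$ be as in Lemma \ref{hilbert}. The case $Y=\IP^n$ shows that $b\geq1$ and $\log(2f)\ll b$. For every variety $Y$ with $H_Y(b)\geq2f$, fix $2f$ monomials of degree $b$ that are linearly independent on $Y$.

Let $P$ be one of our points of degree $f$. We construct varieties
\[
\IP^n=Y_n\supset Y_{n-1}\supset\cdots\supset Y_0=P,\qquad\dim Y_j=j .
\]
Suppose $Y_j\ni P$ is given, with $j\geq1$. By Lemmas \ref{hilbert} and \ref{siegel}, a nonzero integral combination $F$ of the monomials attached to $Y_j$ vanishes at $P$ and has coefficients at most $\sqrt{2f}\exp(bt)$ in absolute value. It does not vanish on $Y_j$. We take for $Y_{j-1}$ a component of $Y_j\cap\{F=0\}$ through $P$. There are at most $b^n$ components, so, given $Y_j$, the number of possibilities for $Y_{j-1}$ is at most
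\[
b^n\bigl(3\sqrt{2f}\exp(bt)\bigr)^{2f}\leq\exp(O(fb)).
\]
Hence there are $\exp(O(f^2/D))$ possibilities for $P$. Since $b\geq1$ forces $D\ll e$, summing over $f\leq e$ gives $N_D(e,t)\leq\exp(c_1e^2/D)$.

For the lower bound, let $a_0=a_0(n,t)$ be large, and let $a\geq a_0$ be the least odd integer with $a^{n-1}\geq nD$. Then $a^{n-1}\ll D$. Put $b=\lfloor e/a^{n-1}\rfloor$. If $c_3$ is small enough, then $b\geq a$. Let $p_1,\ldots,p_{n-1}$ be the first odd primes, and consider the affine equations
\begin{equation}\label{system}
x_1^a=p_1,\quad\ldots,\quad x_{n-1}^a=p_{n-1},\qquad x_n^b+2\sum_{j=1}^{b-1}R_j\,x_n^j+2=0 .
\end{equation}
Here each $R_j\in\Z[x_1,\ldots,x_{n-1}]$ has degree less than $a$ in every variable and coefficients in $[0,\exp(bt/2)]$.

The first $n-1$ equations define a field $K$ of degree $a^{n-1}$, by the linear independence of real radicals, and $2$ is unramified in $K$. The last equation is Eisenstein at the primes above $2$. So \eqref{system} defines one point $P$ of degree $a^{n-1}b\leq e$, and different choices of the $R_j$ give different points. Bounding the Mahler measure of the last polynomial by its length, we find $h(P)\leq t/2+O(1/a+(\log b)/b)\leq t$.

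If a curve contains $P$, then one of the equations does not vanish on it. They all have degree at most $nb$, so by B\'ezout's theorem the curve has degree at least $a^{n-1}/n\geq D$. Therefore
\[
\log N_D(e,t)\geq\tfrac12\,t\,b(b-1)a^{n-1}\gg e^2/D .
\]
This proves Theorem \ref{halphen}.

\section{Proof of Theorem \ref{main}}\label{secmain}
There may be infinitely many curves of small degree, but only finitely many of them matter.

\begin{lemma}\label{finite}
For every real $t$ and every $\eps>0$ there is a finite set $\cC$ of curves in $V$ such that, for large $e$, at most $\exp(\eps e^2)$ of the points counted by $N(V,e,t)$ lie on no curve of $\cC$.
\end{lemma}
\begin{proof}
Embed $V$ in some $\IP^n$, $n\geq2$, by a multiple of $L$. The points in question then have bounded Weil height. By Theorem \ref{halphen} we can fix $D$ such that at most $\exp(\eps e^2/2)$ of them lie on no curve in $\IP^n$ of degree less than $D$. By Northcott's theorem we may ignore the points of degree at most $D^2$.

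Let $P$ be one of the remaining points, and let $C\subseteq\IP^n$ be a curve through $P$ of degree less than $D$. By B\'ezout's theorem, the space $I$ of forms of degree $D$ that vanish at $P$ equals the space of those that vanish on $C$. These forms cut out $C$ as a set, so $I$ determines $C$. The annihilator of $I$ is spanned over $\overline\Q$ by at most $\binom{n+D}{n}$ conjugates of the image of $P$ under the Veronese map. Hence $I$ is a rational subspace of bounded height, and there are only finitely many possibilities for $C$. Those not contained in $V$ meet $V$ in finite sets. We take the others for $\cC$.
\end{proof}

A curve and its normalization differ in finitely many points, so Theorem \ref{curves} applies to every curve in $V$. Fix $t$ and $\eps$, and take $\cC$ from Lemma \ref{finite} with $t+1$ in place of $t$.

A curve $C\notin\cC$ meets the curves of $\cC$ in a finite set. If $\mu_C\leq t$, then Theorem \ref{curves} gives $S_C(t)\leq S_C(t+1)\leq\eps$, and otherwise $S_C(t)=0$. Thus only finitely many curves have $S_C(t)>\eps$. It follows that $S_U(t)$ is finite, and that a positive supremum is attained by a finite non-empty set of curves. Clearly $S_U$ is non-decreasing.

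Lemma \ref{finite} and Theorem \ref{curves}(i) give
\[
\limsup_e e^{-2}\log^+N(U,e,t)\leq\max\{\eps,S_U(t)\}.
\]
Conversely, let $t'<t$ and let $C$ be a curve meeting $U$ with $S_C(t')>0$. Then $\mu_C<t$ and $C\setminus U$ is finite, so Theorem \ref{curves} gives
\[
\liminf_e e^{-2}\log^+N(U,e,t)\geq S_C(t)\geq S_C(t').
\]
Hence all limit points lie between $S_U(t-0)$ and $S_U(t)$, which proves the asymptotic formula.

Finally, suppose that $S_U(t)>0$ and choose $\eps<S_U(t)$. The points outside the curves of $\cC$, and those on the finitely many $C\in\cC$ with $S_C(t)<S_U(t)$, number at most $\exp((S_U(t)-2c)e^2)$ for some $c>0$. This gives the last assertion of Theorem \ref{main}.

\section{Proof of Theorem \ref{threshold}}\label{secthreshold}
We have to produce a curve with small essential minimum from a set of small points. A model bundle $\bG$ on a variety is \emph{big} if it has positive arithmetic volume, in which case it is effective. It is \emph{pseudo-effective} if $\bG+\bB$ is big for every big $\bB$. We use \cite[Theorem 6.4]{Iko15}, in the form given in \cite[Section 2]{QY22}.

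\begin{lemma}[Ikoma]\label{ikoma}
Let $\bG$ be a model bundle on a model $\cX$ of a $j$-dimensional variety, and suppose that $\bG$ is not pseudo-effective. Then there are a birational morphism $\pi:\cX'\to\cX$, with $\cX'$ normal and generically smooth, and an ample $\bA$ on $\cX'$, such that $\bA^j\cdot\pi^*\bG<0$.
\end{lemma}

Choose $\nu(U)<t_0<t_1<t$ and $\eta>0$ with $t_0+\eta<t_1<t-\eta$. Let $\bL'$ be a model bundle within $\eta$ of $\bL$, as in Section \ref{prelim}. The Zariski closure of $\Sigma=\{P\in U:h(P)\leq t_0\}$ has a component $Y$ of dimension $j\geq1$, and $\Sigma\cap Y$ is dense in $Y$.

We claim that $\bG=(\bL'-t_1)|_Y$ is not pseudo-effective. Let $\bB$ be big on $Y$. On $\Sigma\cap Y$ we have $h_{\bG}\leq t_0+\eta-t_1<0$, and $h_{\bB}$ is bounded above because $L$ is ample. So for small rational $\eps>0$ the height of $\bG+\eps\bB$ is negative on a dense set, and $\bG+\eps\bB$ is not big.

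Take $\cX'$ and $\bA$ from Lemma \ref{ikoma}. Let $U'$ be a dense open subset of the generic fibre of $\cX'$ that maps isomorphically onto an open subset of $Y\cap U$. Suppose $j\geq2$, and choose a section $\sigma$ of $m\bA$ as in Lemma \ref{bertini}, with $\eps$ small and $m$ large. Then \eqref{induction} gives
\[
\bA^{j-1}\cdot\pi^*\bG\cdot\dv\sigma=m\bigl(\bA^j\cdot\pi^*\bG+O(\eps)\bigr)<0 .
\]
The generic fibre of $\dv\sigma$ is smooth and irreducible. Its degree grows with $m$, so it is not a component of the complement of $U'$. Hence we may replace $\cX'$ by $\dv\sigma$ and $j$ by $j-1$; this step does not require normality.

Repeating this, we reach the normalization of a curve $C\subseteq V$ that meets $U$, with an ample model bundle $\bA$ such that $\bA\cdot(\bL'-t_1)<0$. Then $\bM=\bA/\deg A$ lies in $\cM$ and satisfies $\bM\cdot\bL<t_1+\eta<t$ and $\bM^2>0$. Parts (i) and (ii) of Theorem \ref{curves} now give both claims of Theorem \ref{threshold}.

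\section{Proof of Theorem \ref{equi}}\label{secequi}
We write $S=S_C$. For $\bM,\bM'\in\cM$ we have
\begin{equation}\label{parallelogram}
\Bigl(\frac{\bM+\bM'}{2}\Bigr)^2=\frac{\bM^2+\bM'^2}{2}-\frac{(\bM-\bM')^2}{4},
\end{equation}
and $(\bM-\bM')^2\leq0$ by Lemma \ref{facts}(i). So Theorem \ref{curves}(iii) shows that $S$ is concave on $(\mu_C,\infty)$. Replacing $\bM$ by $\bM+c$ with $c>0$ shows that it is strictly increasing there. Hence there is $\lambda>0$ such that $S(t')\leq S(t)+\lambda(t'-t)$ for all $t'>\mu_C$. For $\bM\in\cM$ put
\[
\Delta(\bM):=S(t)+\lambda(\bM\cdot\bL-t)-\bM^2/2 .
\]
We have $\bM\cdot\bL\geq\mu_C$, since a multiple of $\bL-s$ has a nonzero small section when $s<\mu_C$. Theorem \ref{curves}(iii) therefore implies that $\Delta\geq0$, and that there is a sequence $\bM_i\in\cM$ with $\Delta(\bM_i)\to0$. Applying $\Delta\geq0$ to a midpoint and using \eqref{parallelogram}, we get
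\begin{equation}\label{cauchy}
-(\bM-\bM')^2\leq4\bigl(\Delta(\bM)+\Delta(\bM')\bigr).
\end{equation}

Let $\varphi$ be a model function at $v$, which means a smooth function if $v=\infty$. These functions are dense among the continuous ones, so it suffices to treat them. We identify $\varphi$ with the corresponding model bundle of degree $0$. Then $h_\varphi(P)$ is the average in Theorem \ref{equi}, and $\bM\cdot\varphi$ is the integral of $\varphi$ against the probability measure $c_1(\bM)_v$. Let $q\geq0$ be the negative of the self-intersection number of $\varphi$. By Lemma \ref{facts}(i), the Cauchy--Schwarz inequality and \eqref{cauchy},
\[
(\bM\cdot\varphi-\bM'\cdot\varphi)^2\leq4q\bigl(\Delta(\bM)+\Delta(\bM')\bigr).
\]
So the measures $c_1(\bM_i)_v$ converge weakly to a probability measure $\rho_v$. With $\ell=\int\varphi\,d\rho_v$, we obtain
\begin{equation}\label{stability}
|\bM\cdot\varphi-\ell|\leq2\sqrt{q\Delta(\bM)}\quad\text{for all }\bM\in\cM .
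\end{equation}

Choose a rational $\tau>0$ with $\lambda\tau q\leq\eta/4$. The points with $h(P)\leq t$ and $h_\varphi(P)\leq\ell-\eta$ have height at most $t+\tau(\ell-\eta)$ with respect to $\bL+\tau\varphi$. Apply Theorem \ref{curves} to this bundle. Either there are only finitely many such points, or there are at most $\exp((S'+o(1))e^2)$ of degree at most $e$, where
\[
S'=\sup\{\bM^2/2:\ \bM\in\cM,\ \bM\cdot(\bL+\tau\varphi)<t+\tau(\ell-\eta/2)\}.
\]
By \eqref{stability}, every $\bM$ in this set satisfies
\begin{align*}
\bM^2/2&\leq S(t)-\Delta(\bM)+2\lambda\tau\sqrt{q\Delta(\bM)}-\lambda\tau\eta/2\\
&\leq S(t)+\lambda^2\tau^2q-\lambda\tau\eta/2\leq S(t)-\lambda\tau\eta/4 .
\end{align*}
Thus $S'<S(t)$. The same argument applies to $-\varphi$. Since $\log N(C,e,t)\sim S(t)e^2$ and $S(t)>0$, Theorem \ref{equi} follows.

\section*{Appendix}
Here we derive \eqref{exPn}, \eqref{extheta} and \eqref{exFS}. An adelic line bundle is nef if its metrics are semipositive and its height is non-negative. Lemma \ref{facts}(ii) remains valid for such bundles \cite{Mor16}.

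\begin{alemma}\label{nef}
Suppose that $\bL$ is nef on the curve $C$. Put $\delta=\deg L|_C$ and $h(C)=(\bL|_C)^2/(2\delta)$, and let $t>0$. If $t\geq2h(C)$, then $S_C(t)=(t-h(C))/\delta$. If $h(C)>0$, then $S_C(t)<t/\delta$.
\end{alemma}
\begin{proof}
We have $\vol_C(s)=2\delta(h(C)-s)$ for $s\leq0$. The choice $s=-t$ in \eqref{defS} gives the second claim. By \cite[Theorem B]{Yua09} and approximation, $\sqrt{\vol_C}$ is concave on $(-\infty,\mu_C)$. If $s_0=2h(C)-t\leq0$, then its left tangent at $s_0$ passes through $(t,0)$. So the infimum in \eqref{defS} is attained at $s_0$, which gives the first claim.
\end{proof}

Consider the Weil height on $\IP^n$. By Lemma \ref{nef} we have $S_{\IP^n}(t)=t$ for $t>0$, and the maximizing curves are the lines over $\Q$ with $h(C)=0$. Such a line has $\mu_C=0$. By Zhang's theorem on small points \cite{Zha92}, it is the closure of a torsion coset in the torus given by the coordinates that do not vanish identically on it. Hence it has a parametrization by $(z_0:z_1)\in\IP^1$ in which each coordinate is $0$, $\pm z_0$ or $\pm z_1$. Conversely, every such parametrization preserves the height. There are $5^{n+1}-2\cdot3^{n+1}+1$ of them that involve both variables, and each line has eight. Now \eqref{exPn} follows from Theorem \ref{main}.

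Next let $L=\cO(1)$ on $\IP^1$, with metrics that depend only on $|z_1/z_0|_v$. Define $\vartheta$ on $[0,1]$ by continuity and
\[
\vartheta(j/m)=-\frac1m\sum_v\log\|z_0^{m-j}z_1^j\|_v .
\]
The monomials are orthogonal at the finite places, and by Cauchy's inequality they are orthogonal up to a factor $m+1$ at infinity. Counting coefficients, we obtain the well-known formula
\[
\vol_{\IP^1}(s)=2\int_0^1\max\{\vartheta(x)-s,0\}\,dx .
\]

For the Euclidean height, $\vartheta(x)=-\frac12(x\log x+(1-x)\log(1-x))$. Thus $h(\IP^1)=1/4$, and Lemma \ref{nef} gives the first part of \eqref{exFS}. Near its maximum, $\vartheta(x)=\mu-(x-\frac12)^2+O((x-\frac12)^4)$, so $\vol_{\IP^1}(\mu-y)\sim\frac83y^{3/2}$ as $y\downarrow0$. The minimum of $3(t-\mu+y)^2/(16y^{3/2})$ is taken at $y=3(t-\mu)$, and this gives the second part.

Finally, let $\theta$ be quadratic, put $\kappa=h(\theta/\theta')$, and consider the height
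\[
h_\theta(\alpha)=\tfrac12\bigl(h(\theta\alpha)+h(\theta'\alpha)\bigr)
\]
on $\IP^1$. Let $\xi_v^+\geq\xi_v^-$ be the numbers $\log|\theta|_v$ and $\log|\theta'|_v$, computed in $\overline\Q_v$. The place $v$ contributes $x\xi_v^+$ to $\vartheta(x)$ if $x\leq\frac12$, and $\frac12\xi_v^++(x-\frac12)\xi_v^-$ if $x\geq\frac12$. By the product formula, $\sum_v\xi_v^\pm=\pm\kappa$. Hence $\vartheta(x)=\kappa\min\{x,1-x\}$. The essential minimum is $\kappa/2$ and $h_\theta(\IP^1)=\kappa/4$. By Lemma \ref{nef}, for $t>0$ we have
\[
S_{\IP^1}(t)=\begin{cases}0&\text{if }t<\kappa/2,\\ t-\kappa/4&\text{if }t\geq\kappa/2.\end{cases}
\]
Incidentally, this shows that the function in Theorem \ref{main} can jump.

If $\theta\notin\Q(\alpha)$, then $\theta\alpha$ and $\theta'\alpha$ are conjugate, so $h(\theta\alpha)=h_\theta(\alpha)$. On the other hand, the $\alpha$ with $[\Q(\theta,\alpha):\Q]\leq e$ and $h(\theta\alpha)\leq t$ correspond to points of the projective line over $\Q(\theta)$, for which $\delta=2$. So there are $\exp((t/2+o(1))e^2)$ of them, and the same holds with $\theta'$ in place of $\theta$. These two counts give the upper bound in \eqref{extheta}, and the lower bound $t/2$. If $t>\kappa/2$, then $t-\kappa/4>t/2$, so almost all $\alpha$ with $h_\theta(\alpha)\leq t$ satisfy $\theta\notin\Q(\alpha)$. This gives the remaining lower bound.

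\end{document}
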